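\documentclass[a4paper,11pt]{article}
\usepackage{amssymb,amsfonts,amsmath,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{definition}{Definition}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{assumption}{Assumption}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}

\begin{document}
\title{Uniqueness, non-degeneracy and orbital stability of ground states for the Half-wave-Schr\"odinger equation with any subcritical power}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the ground states of the Half-wave-Schr\"odinger equation in the plane for every real power $1<p<5$. First, we prove that they are non-degenerate. Secondly, we prove that they are unique up to phase and translation. Both results remain true for the operator $-\partial_{xx}+|D_y|^{2s}$ with any $0<s<1$ and any subcritical power. Finally, assuming local well-posedness in the energy space, we show that the standing waves are orbitally stable exactly when $p<7/3$. In place of radial oscillation theory, the proof uses a cone of functions which are monotone after one integration in $y$.
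\end{abstract}

\section{Introduction}
This paper is concerned with the focusing Half-wave-Schr\"odinger equation
\begin{equation}\label{WS}
i\partial_t\psi+\partial_{xx}\psi-|D_y|\psi+|\psi|^{p-1}\psi=0\qquad\mbox{in }\R\times\R^2,
\end{equation}
where $1<p<5$ and $|D_y|=\sqrt{-\partial_{yy}}$.

The defocusing cubic version of \eqref{WS} goes back to Xu~\cite{Xu}. The study of the solitary waves was begun by Bahri, Ibrahim and Kikuchi~\cite{BIK}. The energy space is $X:=H^1_xL^2_y\cap L^2_xH^{1/2}_y$, and the mass and the energy are
\[
\mathcal M(u):=\frac12\|u\|_{L^2}^2,\qquad
\mathcal H(u):=\frac12\|\partial_xu\|_{L^2}^2+\frac12\||D_y|^{\frac12}u\|_{L^2}^2-\frac1{p+1}\|u\|_{L^{p+1}}^{p+1}.
\]
For $\omega>0$, the function $e^{i\omega t}Q_\omega$ solves \eqref{WS} if and only if
\begin{equation}\label{sp}
-\partial_{xx}Q_\omega+|D_y|Q_\omega+\omega Q_\omega-|Q_\omega|^{p-1}Q_\omega=0\qquad\mbox{in }\R^2 .
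\end{equation}
The solitary waves of the Benjamin-Ono-Zakharov-Kuznetsov equation satisfy the same equation (see \cite{EPB}). A \emph{ground state} is a non-trivial solution to \eqref{sp} in $X$ with the least action $\mathcal S_\omega:=\mathcal H+\omega\mathcal M$. By \cite[Theorem 1.1]{BIK}, ground states exist, and they are the minimizers of $\mathcal S_\omega$ on the Nehari manifold $\{u\ne0\mid\langle\mathcal S_\omega'(u),u\rangle=0\}$.

Their uniqueness and non-degeneracy were left as open problems in \cite{BIK} (see also \cite{Chen}). Our first theorem solves both problems in the whole range of $p$.

\begin{theorem}\label{main}
Let $1<p<5$ and $\omega>0$. There is a positive function $Q_\omega$, even in $x$ and in $y$, such that the set of ground states to \eqref{sp} is
\[
\mathcal O_\omega:=\{e^{i\theta}Q_\omega(\cdot+z)\mid\theta\in\R,\ z\in\R^2\}.
\]
Moreover, the kernel of $-\partial_{xx}+|D_y|+\omega-pQ_\omega^{p-1}$ in $L^2(\R^2)$ is spanned by $\partial_xQ_\omega$ and $\partial_yQ_\omega$.
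\end{theorem}

Theorem \ref{main} will follow from a result on the more general equation
\begin{equation}\label{eq}
AQ+Q=Q^p\quad\mbox{in }\R^2,\qquad A:=-\partial_{xx}+|D_y|^{2s},
\end{equation}
in the Sobolev subcritical range
\begin{equation}\label{sub}
0<s\le1,\qquad p>1,\qquad(1-s)p<1+3s .
\end{equation}
A \emph{positive solution} is a solution $Q\ge0$, $Q\neq0$ in $H^1_xL^2_y\cap L^2_xH^s_y$. Its \emph{Morse index} is the number of negative eigenvalues of $L_+:=A+1-pQ^{p-1}$, counted with multiplicity.

\begin{theorem}\label{general}
Assume \eqref{sub}.
\begin{enumerate}
\item[\rm(i)] If $Q$ is a positive solution to \eqref{eq} of Morse index one, then $\ker L_+=\operatorname{span}\{\partial_xQ,\partial_yQ\}$.
\item[\rm(ii)] Up to translations, \eqref{eq} has exactly one positive solution of Morse index one.
\end{enumerate}
\end{theorem}

\begin{remark}
\begin{enumerate}
\item[\rm(i)] The case $s=1$ is due to Kwong~\cite{Kwong}, whose uniqueness theorem we use. The closest earlier work on \eqref{eq} is by Gou, Hajaiej and Stefanov~\cite{GHS}. They obtained uniqueness for $s$ close to $1$, and for general $s$ under a non-degeneracy assumption.
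\item[\rm(ii)] For the isotropic operator $(-\Delta)^s$, the corresponding theorem was proved by Frank and Lenzmann~\cite{FL} and by Frank, Lenzmann and Silvestre~\cite{FLS}. They count the sign changes of a radial eigenfunction. This argument, like the later ones in \cite{FW,JZZ}, needs profiles which depend on one variable only.
\item[\rm(iii)] We make no claim about the existence of positive solutions of higher Morse index.
\end{enumerate}
\end{remark}

Next, we turn to the stability of the standing waves. We adopt the hypothesis on the Cauchy problem made in \cite{BIK}.

\begin{assumption}\label{ass}
For each $\psi_0\in X$, \eqref{WS} has a unique solution $\psi\in C([0,T),X)$ with $\psi(0)=\psi_0$, where $T>0$ depends only on $\|\psi_0\|_X$. This solution conserves $\mathcal M$ and $\mathcal H$.
\end{assumption}

\begin{definition}
A set $\Sigma\subset X$ is \emph{stable} if for each $\varepsilon>0$ there is $\delta>0$ such that $\operatorname{dist}_X(\psi_0,\Sigma)<\delta$ implies $\operatorname{dist}_X(\psi(t),\Sigma)<\varepsilon$ for all $t\in\R$. The wave $e^{i\omega t}Q_\omega$ is \emph{orbitally stable} if $\mathcal O_\omega$ is stable.
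\end{definition}

\begin{theorem}\label{stab}
Let $1<p<5$ and $\omega>0$, and suppose that Assumption \ref{ass} holds. Then $e^{i\omega t}Q_\omega$ is orbitally stable if and only if $p<\frac73$.
\end{theorem}

\begin{remark}
\begin{enumerate}
\item[\rm(i)] The instability for $p>7/3$ is \cite[Theorem 1.3]{BIK}. For $p<7/3$, \cite[Theorem 1.2]{BIK} gives the stability of the set of all energy minimizers of a given mass. We show that this set is a single orbit, and we settle the $L^2$-critical case $p=7/3$.
\item[\rm(ii)] Chen~\cite{Chen} proved global well-posedness in $X$ for $1<p\le2$. In that range Theorem \ref{stab} is unconditional.
\end{enumerate}
\end{remark}

The main point is to exclude an element $\phi$ of $\ker L_+$ which is even in $x$ and $y$. By scaling, $\phi$ is orthogonal to $Q$. It is also orthogonal to the first eigenfunction $U$ of $L_+$. Hence $\phi/U$ and $Q/U$ are uncorrelated for the measure $U^2dxdy$. If both were increasing in $|x|$ and $|y|$, this would conflict with a correlation inequality of the type in \cite{FKG}.

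Such monotonicity usually comes from total positivity (see \cite{Karlin}, and \cite{Albert} for an application to solitary waves on the line). The Poisson kernel does not have this property. We show that $e^{-t|D_y|}$ nevertheless preserves the monotonicity of \emph{running averages} in $y$, and that this weaker property is enough. To couple it with the variable $x$, we prove by a sliding argument that $\int_0^bQ(x,y)\,dy$ is totally positive of order two in $(x,b)$. Uniqueness then follows by continuation in $s$, as in \cite{FL}.

The plan of the paper is the following. Section \ref{sec-mono} introduces the cone and proves the total positivity. Sections \ref{sec-nondeg} and \ref{sec-uniq} contain the proofs of non-degeneracy and uniqueness. Theorem \ref{stab} is proved in Sections \ref{sec-stab} and \ref{sec-instab}. The appendices collect basic properties of positive solutions and a compactness result.

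We shall use the following notations.
\begin{enumerate}
\item[\rm(i)] $(\cdot,\cdot)$ is the $L^2$ inner product, and $C_0$ is the space of continuous functions on $\R^2$ vanishing at infinity. A function on $\R^2$ is \emph{even} if it is even in each variable. $L^2_e$ and $Y$ are the subspaces of real even functions in $L^2$ and in $L^1\cap C_0$.
\item[\rm(ii)] ``Increasing'' and ``decreasing'' are meant in the wide sense. A positive solution is \emph{centered} if it is even and strictly decreasing in $|x|$ and in $|y|$. Every positive solution has a centered translate (Proposition \ref{basic}).
\item[\rm(iii)] $P_t(y)$ and $G(x,y)$ are the convolution kernels of $e^{-t|D_y|^{2s}}$ and $(A+1)^{-1}$.
\item[\rm(iv)] We put $W:=Q^{p-1}$ and $L_\nu:=A+1-\nu W$, so that $L_+=L_p$. We also put $L_-:=L_1$.
\end{enumerate}

\section{Monotonicity result}\label{sec-mono}
This section sets up the order structure. For a continuous function $f$ on $[0,\infty)$, we write
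\[
If(b):=\int_0^bf(y)\,dy .
\]
For positive $u$ and $v$, we write $v\preceq u$ if $Iu/Iv$ is increasing, that is, if $v/Iv\le u/Iu$. (In statistics this is called the reversed hazard rate order.) Note that $mu\preceq u$ whenever $m>0$ is decreasing. On functions of $(x,y)$, the operator $I$ acts in $y$.

\begin{definition}
An even function $u\in C_0$ is \emph{admissible} if it is positive, decreasing in $|x|$ and in $|y|$, and
\[
u(x,\cdot)\preceq u(x',\cdot)\qquad\mbox{for }0\le x\le x'.
\]
For such $u$, we denote by $\cC(u)$ the set of real even $f\in C_0$ such that $(If/Iu)(x,b)$ is increasing in $x\ge0$ and in $b>0$.
\end{definition}

The set $\cC(u)$ is a convex cone which contains $\pm u$. If $0\le f\in\cC(v)$ and $v\in\cC(u)$, then $f\in\cC(u)$. Both notions pass to uniform limits, provided that the limit of $u$ is positive.

A family of probability measures on $(0,\infty)$ is \emph{stochastically increasing} if the measure of every $(L,\infty)$ increases with the parameter. The integral of every integrable increasing function then increases too. By Chebyshev's inequality, this is the case if each measure has an increasing density with respect to the preceding ones.

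We begin with a form of Chebyshev's inequality for functions which are monotone in the mean (see Biernacki~\cite{Bier}).

\begin{lemma}\label{cheb}
Let $u>0$, $h$ and $k$ be continuous on $[0,\infty)$. Put $\bar h=I(hu)/Iu$ and $\bar k=I(ku)/Iu$. Then $\bar k$ is increasing if and only if $k\ge\bar k$, and
\begin{equation}\label{cov}
I(hku)=\bar h\,\bar k\,Iu+I\big((h-\bar h)(k-\bar k)u\big).
\end{equation}
In particular, if $\bar k$ is increasing and $v\preceq u$, then
\begin{equation}\label{cheb2}
I(kv)/Iv\le\bar k\le k .
\end{equation}
\end{lemma}
\begin{proof}
We have $\bar k'=(k-\bar k)u/Iu$, and likewise for $\bar h$. Hence the two sides of \eqref{cov} have the same derivative. For \eqref{cheb2}, take $h=v/u$. Then $\bar h=Iv/Iu$ is decreasing, so the last term in \eqref{cov} is non-positive.
\end{proof}

The next lemma is our substitute for the total positivity of $P_t$.

\begin{lemma}\label{poisson}
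Let $u,f,g$ be bounded continuous even functions on $\R$, with $u$ positive and decreasing in $|y|$. If
\begin{equation}\label{pair}
\frac{If}{Iu}(b)\le\frac{Ig}{Iu}(b')\qquad\mbox{for all }0<b\le b',
\end{equation}
then \eqref{pair} also holds for $P_t*u$, $P_t*f$ and $P_t*g$.
\end{lemma}
\begin{proof}
The probability measure $P_t\,dy$ is the weak limit of the kernels of $(1+\frac tn|D_y|^{2s})^{-n}$. So it suffices to treat the kernel $k$ of $(1+\tau|D_y|^{2s})^{-1}$, $\tau>0$. For $s<1$, we have
\[
\frac1{1+\tau|\eta|^{2s}}=\frac{\sin\pi s}\pi\int_0^\infty
\frac{\tau\lambda^s}{1+2\tau\lambda^s\cos\pi s+\tau^2\lambda^{2s}}\,\frac{d\lambda}{\lambda+\eta^2}.
\]
Thus $k(y)=\int_0^\infty e^{-\lambda|y|}d\varrho(\lambda)$ for a positive measure $\varrho$. This is also true for $s=1$. In particular, $k*u$ is again decreasing in $|y|$.

By Fubini's theorem,
\begin{equation}\label{repy}
\frac{I(k*f)}{I(k*u)}(b)=\int_0^\infty\frac{If}{Iu}\,d\pi_b,\qquad
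d\pi_b(c):=\frac{k(b-c)-k(b+c)}{I(k*u)(b)}\,Iu(c)\,dc .
\end{equation}
Here $\pi_b$ is a probability measure, and
\[
k(b-c)-k(b+c)=\int_0^\infty2\sinh(\lambda\min\{b,c\})\,e^{-\lambda\max\{b,c\}}\,d\varrho(\lambda).
\]
Fix $L>0$. For $b\le L<c$, this expression divided by $b$ is increasing in $b$, while $I(k*u)(b)/b$ is decreasing. Hence $\pi_b((L,\infty))$ is increasing for $b\le L$. For $c<L\le b$, the expression is decreasing in $b$, while $I(k*u)(b)$ is increasing. Hence $\pi_b((0,L))$ is decreasing for $b\ge L$. Therefore $\pi_b$ is stochastically increasing.

By \eqref{pair}, the increasing function $c\mapsto\sup_{(0,c]}If/Iu$ lies between $If/Iu$ and $Ig/Iu$. Integrating it against $\pi_b$ and $\pi_{b'}$ gives the result.
\end{proof}

\begin{lemma}\label{free}
Let $u$ be admissible and $f\in\cC(u)$. Then $e^{-tA}u$ is admissible and $e^{-tA}f\in\cC(e^{-tA}u)$.
\end{lemma}
\begin{proof}
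We treat the two factors of $e^{-tA}$ separately. Both preserve positivity and monotonicity in $|x|$ and $|y|$. Put $H=If/Iu$.

For $e^{-t|D_y|^{2s}}$, apply Lemma \ref{poisson} with the weight $u(x,\cdot)$ to $u(x',\cdot)$ and to $f(x,\cdot)$. This gives the admissibility, and the monotonicity of the new ratio in $b$. Formula \eqref{repy} is also valid for $k=P_t$, and it writes the new ratio as $\int H(x,c)\,d\pi_{x,b}(c)$. For $x\le x'$, the density $d\pi_{x',b}/d\pi_{x,b}$ is a multiple of $Iu(x',c)/Iu(x,c)$, which is increasing in $c$. Hence the new ratio is increasing in $x$.

For $e^{t\partial_{xx}}$, the new values of $If/Iu$ and $u/Iu$ at $(x,b)$ are the averages of the old values at $(\xi,b)$, for the probability measure proportional to
\[
e^{-\xi^2/4t}\cosh(x\xi/2t)\,Iu(\xi,b)\,d\xi,\qquad\xi>0 .
\]
Increasing $x$ or $b$ multiplies this density by an increasing function of $\xi$. Since $H$ is increasing in both variables and $u/Iu$ is increasing in the first, the claim follows.
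\end{proof}

We also need to multiply by potentials.

\begin{lemma}\label{mult}
Let $u$ and $q$ be admissible, with $q\in\cC(u)$ and $\partial_xq$ continuous. Let $m=\alpha+\beta q^\theta$, where $\alpha\ge0$ and $\beta,\theta>0$.
\begin{enumerate}
\item[\rm(i)] $I(q^\theta u)/Iu$ is decreasing in $x$ and in $b$, and strictly so if $q$ is strictly decreasing in $|x|$ and in $|y|$.
\item[\rm(ii)] $mu$ is admissible, and $mf\in\cC(mu)$ for all $f\in\cC(u)$. More precisely,
\begin{equation}\label{repm}
\frac{I(mf)}{I(mu)}(x,b)=\int_{(0,b]}\frac{If}{Iu}(x,c)\,d\pi_{x,b}(c),
\end{equation}
where the probability measures $\pi_{x,b}$ are stochastically increasing in $x$ and in $b$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $0\le x<x'$. By \eqref{cheb2}, the average of a decreasing function over $(0,b)$ does not increase when the weight $u(x,\cdot)$ is replaced by $u(x',\cdot)$. Together with the monotonicity of $q$, this gives (i).

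We claim that $\rho:=I(q^\theta u)/(q^\theta Iu)\ge1$ is decreasing in $x$. Let $\xi\in[x,x']$, and put $v=q(\xi,\cdot)^\theta u(x,\cdot)$ and $k=\partial_x\log q(\xi,\cdot)$. Then
\[
v\preceq u(x,\cdot)\preceq q(x,\cdot)\preceq q(\xi,\cdot).
\]
The admissibility of $q$ gives $\partial_x\log(q/Iq)\ge0$, which says that $k\ge\bar k$ for the weight $q(\xi,\cdot)$. Hence, by \eqref{cheb2},
\[
\partial_\xi\int_0^b\Big(\frac{q(\xi,y)}{q(\xi,b)}\Big)^\theta u(x,y)\,dy
=\frac{\theta}{q(\xi,b)^\theta}\big(I(kv)-k\,Iv\big)(b)\le0 .
\]
We integrate this from $x$ to $x'$, divide by $Iu(x,b)$, and then change the weight to $u(x',\cdot)$ as above. This proves the claim.

It follows that
\[
\sigma:=\frac{m\,Iu}{I(mu)}=\Big(1+\frac{\beta q^\theta}{\alpha+\beta q^\theta}(\rho-1)\Big)^{-1}\in(0,1]
\]
is increasing in $x$. So is $mu/I(mu)=\sigma u/Iu$, and hence $mu$ is admissible. Next, an integration by parts in $y$ gives
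\begin{equation}\label{ibp}
I(mf)(b)=m(b)If(b)+\int_0^bIf\,d(-m).
\end{equation}
This is \eqref{repm}, with
\[
\pi_{x,b}((0,L])=\frac{I(mu)(x,L)}{I(mu)(x,b)}\big(1-\sigma(x,L)\big)\qquad(L<b).
\]
Both factors are non-negative and decreasing in $x$ and in $b$, which proves (ii).
\end{proof}

We now come to the main result of this section. Its proof is a two-point version of the sliding method of \cite{BN}.

\begin{proposition}\label{TP}
Assume \eqref{sub}. Every centered positive solution $Q$ to \eqref{eq} is admissible.
\end{proposition}
\begin{proof}
To include the end points, we put $J_bf:=\frac{1+b}bIf(b)$ for $0<b<\infty$, $J_0f:=f(0)$ and $J_\infty f:=\int_0^\infty f$. By Proposition \ref{basic}, $Q$ and $\partial_xQ$ belong to $L^1\cap C_0$. Hence $x\mapsto Q(x,\cdot)\in L^1\cap L^\infty(\R)$ is continuous and tends to zero at infinity. Thus
\[
j(x,b):=J_bQ(x,\cdot)
\]
is positive and continuous on $\R\times[0,\infty]$, and $\sup_bj(x,b)\to0$ as $x\to\infty$.

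Put $Q^t(x):=P_t*Q(x,\cdot)$. For each $b\in[0,\infty]$, the function $j(\cdot,b)$ is $C^2$ and
\begin{equation}\label{eqj}
\partial_{xx}j(x,b)+\partial_tJ_bQ^t(x)\big|_{t=0}=J_b(Q-Q^p)(x,\cdot).
\end{equation}
For $b<\infty$, this holds because $\partial_{xx}Q$ and $|D_y|^{2s}Q$ belong to $C_0$. For $b=\infty$ the second term vanishes, and \eqref{eqj} follows by integrating $Q=G*Q^p$ in $y$.

For $\delta,\varepsilon\ge0$, we define
\[
\Theta_{\delta,\varepsilon}(x,x',b,b'):=\frac{J_{b'}(Q(x',\cdot)+\varepsilon)}{j(x,b')}\cdot\frac{j(x,b)}{j(x'+\delta,b)}\in(0,\infty]
\]
on the set $\mathcal D:=\{0\le x\le x'<\infty,\ 0\le b\le b'\le\infty\}$. We have to prove that $\Theta_{0,0}\ge1$.

\medskip
\underline{\textit{Step 1}:} Let $\delta>0$, and suppose that $\Theta_{\delta,\varepsilon}\ge1$ on $\mathcal D$, with equality at $(x,x',b,b')$. We claim that
\begin{equation}\label{contact}
\varepsilon>0\qquad\mbox{and}\qquad p\,(Q(x',0)+\varepsilon)^{p-1}>1 .
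\end{equation}
Assume that \eqref{contact} fails. Since $Q$ is strictly decreasing in $|x|$, the equality forces $x<x'$ and $b<b'$. Moreover, $b'<\infty$ if $\varepsilon>0$. We put
\[
f_1=Q(x,\cdot),\qquad f_2=Q(x',\cdot)+\varepsilon,\qquad f_3=Q(x'+\delta,\cdot).
\]
By Lemma \ref{poisson}, the function
\[
Z(t,\xi,\xi'):=J_bQ^t(\xi)\,J_{b'}(Q^t(\xi')+\varepsilon)-J_{b'}Q^t(\xi)\,J_bQ^t(\xi'+\delta)
\]
is non-negative for $t\ge0$ and $|\xi|\le\xi'$. It vanishes at $(0,x,x')$, so $(\partial_t+\partial_{\xi\xi}+\partial_{\xi'\xi'})Z\ge0$ there. The failure of \eqref{contact} gives $(Q-Q^p)(x',\cdot)\le f_2-f_2^p$. We use \eqref{eqj} and divide by the common value of the two products in $Z$. The linear terms cancel, and we obtain
\begin{equation}\label{V}
V:=\frac{J_{b'}f_2^p}{J_{b'}f_2}-\frac{J_bf_3^p}{J_bf_3}+a(b)-a(b')\le0,\qquad a(c):=\frac{J_cf_1^p}{J_cf_1}.
\end{equation}

We now show that $V>0$. Let $\kappa:=J_bf_3/J_bf_1=J_{b'}f_2/J_{b'}f_1\in(0,1)$ and $g:=\kappa f_1$. From $\Theta_{\delta,\varepsilon}\ge1$, we have
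\[
If_3\le Ig\ \mbox{ on }[0,b'],\qquad Ig\le If_2\ \mbox{ on }[b,b'],
\]
with equality at $b$ and at $b'$, respectively. We recall a classical majorization inequality: if $f>0$ is decreasing, $h>0$ and $If\le Ih$ on $[0,c]$, then
\begin{equation}\label{major}
\int_0^c(h^p-f^p)\ge p\int_0^cf^{p-1}(h-f)\ge0 .
\end{equation}
The last step is the integration by parts \eqref{ibp}. In particular, $D:=\int_0^b(g^p-f_3^p)\ge0$.

Let $\tilde f$ be equal to $f_3$ on $[0,b]$ and to $g$ on $[b,b')$. We have $f_3(b)=g(b)$: for $b=0$ this is the definition of $\kappa$, and for $b>0$ the function $Ig-If_3$ has an interior minimum at $b$. Hence $\tilde f$ is decreasing. Since $f_3\le f_2$, we also have $I\tilde f\le If_2$ on $[0,b']$. By \eqref{major},
\[
\int_0^{b'}f_2^p\ge\int_0^{b'}\tilde f^p=\int_0^{b'}g^p-D .
\]
Therefore
\[
V\ge(1-\kappa^{p-1})\big(a(b)-a(b')\big)+D\Big(\frac1{Ig(b)}-\frac1{Ig(b')}\Big),
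\]
where the last term is absent if $b=0$. The function $a$ is strictly decreasing, because $f_1$ is. Thus $V>0$, which contradicts \eqref{V}.

\medskip
\underline{\textit{Step 2}:} Suppose that $\Theta_{0,0}<1$ at some point, where we may take $b'<\infty$. Then there is $\delta_0>0$ such that $\Theta_{\delta_0,\varepsilon}<1$ at this point for all small $\varepsilon>0$. Since $Q$ is decreasing in $|y|$, we have $IQ(x,b)/b\ge IQ(x,b')/b'$ and $IQ(x'+\delta,b)\le bQ(x'+\delta,0)$. Hence
\[
\Theta_{\delta,\varepsilon}\ge\varepsilon/Q(x'+\delta,0).
\]
It follows that the set $\{(\delta,z)\in[\delta_0,\infty)\times\mathcal D\mid\Theta_{\delta,\varepsilon}(z)\le1\}$ is non-empty and compact. Take a point $(\delta_\varepsilon,z_\varepsilon)$ in it with the largest $\delta$. Then $\Theta_{\delta_\varepsilon,\varepsilon}\ge1$ on $\mathcal D$, with equality at $z_\varepsilon$.

Let $\varepsilon\to0$. By Step 1, the coordinate $x'_\varepsilon$ of $z_\varepsilon$ stays bounded. Since $\Theta_{\delta_\varepsilon,0}(z_\varepsilon)\le1$, the value $j(x_\varepsilon'+\delta_\varepsilon,b_\varepsilon)$ stays away from zero, so $\delta_\varepsilon$ is bounded too. Along a subsequence, $(\delta_\varepsilon,z_\varepsilon)\to(\delta_*,z_*)$ with $\delta_*\ge\delta_0$. We get $\Theta_{\delta_*,0}\ge1$ where $b'<\infty$, and by continuity on all of $\mathcal D$. We also get $\Theta_{\delta_*,0}(z_*)\le1$. This contradicts Step 1 with $\varepsilon=0$.
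\end{proof}

\section{Non-degeneracy result}\label{sec-nondeg}
Here we prove Theorem \ref{general} (i). Throughout the section, \eqref{sub} holds and $Q$ is a centered positive solution.

By the Dyson series, $e^{-tL_\nu}$ is a strongly continuous semigroup on both $L^2$ and $C_0$. For $\nu\ge1$ and $f\ge0$, it satisfies $e^{-t}e^{-tA}f\le e^{-tL_\nu}f\le e^{Ct}e^{-tA}f$. In particular, $e^{-L_\nu}$ is bounded from $L^2$ to $C_0$.

\begin{lemma}\label{flow}
Let $\nu\ge1$ and $t>0$. Let $u$ be admissible and $Q,f\in\cC(u)$. Then $e^{-tL_\nu}u$ is admissible, and both $Q$ and $e^{-tL_\nu}f$ belong to $\cC(e^{-tL_\nu}u)$.
\end{lemma}
\begin{proof}
We use a splitting scheme in which the potential evolves as well. Let $\tau=t/N$, $E=e^{-\tau(A+1)}$ and $(q_0,u_0,f_0)=(Q,u,f)$. Given $(q_n,u_n,f_n)$, we put $m_\nu=1+\tau\nu q_n^{p-1}$ and
\[
q_{n+1}=E(m_1q_n),\qquad u_{n+1}=E(m_\nu u_n),\qquad f_{n+1}=E(m_\nu f_n).
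\]
Each $\partial_xq_n$ is continuous. We claim that $q_n$ and $u_n$ are admissible and that $q_n,f_n\in\cC(u_n)$.

For $n=0$, this follows from Proposition \ref{TP}. Assume it for $n$. By Lemma \ref{mult} (ii), the functions $m_1q_n$, $m_1u_n$ and $m_\nu u_n$ are admissible, and
\[
m_\nu f_n\in\cC(m_\nu u_n),\qquad m_1q_n\in\cC(m_1u_n).
\]
Moreover, $I(m_1u_n)/I(m_\nu u_n)=(1+\tau w)/(1+\tau\nu w)$, where $w=I(q_n^{p-1}u_n)/Iu_n$ is decreasing by Lemma \ref{mult} (i). Thus $m_1u_n\in\cC(m_\nu u_n)$, and hence $m_1q_n\in\cC(m_\nu u_n)$. Lemma \ref{free} now gives the claim for $n+1$.

Let $f(t')=e^{-t'L_\nu}f$. By the Duhamel formula and strong continuity,
\[
Q=E(Q+\tau Q^p)+o(\tau),\qquad f((n+1)\tau)=E\big((1+\tau\nu W)f(n\tau)\big)+o(\tau)
\]
in $C_0$, uniformly for $n<N$. Since $E$ is a contraction, the discrete Gronwall inequality gives first $\max_{n\le N}\|q_n-Q\|_{L^\infty}\to0$, and then $f_N\to f(t)$ uniformly as $N\to\infty$. The same holds for $u_N$, and we pass to the limit.
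\end{proof}

The essential spectrum of $L_+$ is $[1,\infty)$, and $\langle L_+Q,Q\rangle<0$. By the Perron-Frobenius theorem, the lowest eigenvalue $\lambda_0<0$ is simple and has a positive even eigenfunction $U\in C_0$. Since $U=G*((pW+\lambda_0)U)$, the derivative $\partial_xU$ is continuous.

\begin{lemma}\label{strict}
$U$ is admissible, and $K:=IQ/IU$ is strictly increasing in $x\ge0$ and in $b>0$.
\end{lemma}
\begin{proof}
As $t\to\infty$, the function $e^{\lambda_0t}e^{-tL_+}Q$ tends to a positive multiple of $U$ in $L^2$, and hence uniformly. By Lemma \ref{flow} with $\nu=p$ and $u=Q$, we see that $U$ is admissible and $Q\in\cC(U)$.

We apply Lemma \ref{flow} again, with $\nu=1$ and $u=U$. Since $L_1U=(\lambda_0+(p-1)W)U$, we find that
\[
\frac{IQ}{I(e^{-tL_1}U)}=K\cdot\big(1+t\lambda_0+t(p-1)w+o(t)\big),\qquad w:=\frac{I(WU)}{IU},
\]
is increasing in both variables. By Lemma \ref{mult} (i), $w$ is strictly decreasing in both variables. Letting $t\to0$, we see that $K$ cannot take the same value at two distinct ordered points.
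\end{proof}

The following correlation inequality replaces the count of sign changes in \cite{FL,FLS}.

\begin{lemma}\label{corr}
If $\phi\in\cC(U)\cap L^2$ and $(\phi,U)=(\phi,Q)=0$, then $\phi=0$.
\end{lemma}
\begin{proof}
Put $h=\phi/U$ and $k=Q/U$. Let $\bar h$ and $\bar k$ be their averages in $y$ for the weight $U^2$, as in Lemma \ref{cheb}. By Lemma \ref{mult} (ii) with $u=q=m=U$, both are increasing in $x$ and in $b$. In particular, $h\ge\bar h$. By \eqref{repm} and Lemma \ref{strict}, we have $k\ge K\ge\bar k$, and for each $x$ the inequality $k>K$ holds on a dense set of $y$.

We restrict ourselves to the set of full measure of those $x$ for which $U(x,\cdot)$, $Q(x,\cdot)$ and $\phi(x,\cdot)$ are in $L^2$. Let $\bar h_\infty(x)$ and $\bar k_\infty(x)$ be the limits of $\bar h$ and $\bar k$ as $b\to\infty$. Both are increasing. Since $U(x,\cdot)$ is decreasing, $U(x,b)=o(b^{-1/2})$, and the boundary term in \eqref{ibp} tends to zero. Thus $\bar k_\infty(x)=\int K(x,c)\,d\pi_x(c)$ for stochastically increasing probability measures $\pi_x$ on $(0,\infty)$. By Lemma \ref{strict}, $\bar k_\infty$ is strictly increasing.

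Put $n(x)=\int_0^\infty U^2dy$. It follows from \eqref{cov} that
\[
0=\frac14(\phi,Q)=\int_0^\infty\bar h_\infty\bar k_\infty\,n\,dx+\int_0^\infty\!\!\int_0^\infty(h-\bar h)(k-\bar k)U^2\,dydx .
\]
We have $\int_0^\infty\bar h_\infty n\,dx=\frac14(\phi,U)=0$. By Chebyshev's inequality, the first term is non-negative, and it vanishes only if $\bar h_\infty=0$. The second term is non-negative, and it vanishes only if $h=\bar h$, that is, if $h$ does not depend on $y$. Hence $h=\bar h_\infty=0$.
\end{proof}

\begin{proposition}\label{second}
Zero is not the second eigenvalue of $L_+$ on $L^2_e$.
\end{proposition}
\begin{proof}
Suppose that it is. Let $\Pi$ be the orthogonal projection onto $\ker L_+\cap L^2_e$. Since $Q$ is in the range of $L_+$ by Proposition \ref{basic} (iii), we have $\Pi Q=0$.

We first find $f\in\cC(Q)\cap L^2$ with $\Pi f\ne0$. Let $\alpha$ and $\beta$ be increasing $C^1$ functions on $[0,\infty)$ which vanish near $0$ and are constant near $\infty$. The even extension of
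\[
f=\partial_y\big(\alpha(x)\beta(y)\,IQ(x,y)\big)
\]
belongs to $\cC(Q)\cap L^2$, because $If/IQ=\alpha\beta$. Suppose that $g\in L^2_e\cap C_0$ is orthogonal to all these functions. Taking differences, we may use arbitrary $\alpha,\beta\in C_c^1(0,\infty)$. Then $\int_0^\infty g(x,y)\chi'(y)\,dy=0$ for all $x>0$ and all $\chi\in C_c^1(0,\infty)$. So $g$ does not depend on $y$, and $g=0$. As $\ker L_+\subset C_0$, the required $f$ exists.

Adding a multiple of $Q$, we may also assume $(f,U)=0$. Since $L_+\ge0$ on the orthogonal complement of $U$ in $L^2_e$, we have $e^{-tL_+}f\to\phi:=\Pi f$ in $L^2$, and hence uniformly. By Lemma \ref{flow},
\[
e^{-tL_+}f\in\cC(e^{\lambda_0t}e^{-tL_+}Q).
\]
Letting $t\to\infty$, we get $\phi\in\cC(U)$. But $\phi\neq0$ and $(\phi,U)=(\phi,Q)=0$, which contradicts Lemma \ref{corr}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{general} {\rm(i)}]
We may assume that $Q$ is centered. Since the Morse index is one, the second eigenvalue of $L_+$ on $L^2_e$ (in the min-max sense) is non-negative. By Proposition \ref{second}, it is positive. Every real function is the sum of an even function, a function odd in $x$ and a function odd in $y$. The last two classes are covered by Proposition \ref{basic} (iv).
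\end{proof}

\section{Uniqueness result}\label{sec-uniq}
In this section we connect \eqref{eq} to the case $s=1$, following the strategy of Frank and Lenzmann~\cite{FL}.

\begin{proof}[Proof of Theorem \ref{general} {\rm(ii)}]
Let $(s_0,p)$ satisfy \eqref{sub}. Then $(s,p)$ satisfies \eqref{sub} for all $s\in[s_0,1]$. We define
\[
F:[s_0,1]\times Y\to Y,\qquad F(s,u):=u-G_s*u_+^p .
\]
By Lemma \ref{kernel}, $F$ and $\partial_uF$ are continuous. By Proposition \ref{basic}, the zeros of $F$ with $u\ne0$ are exactly the centered positive solutions. They form a compact set $\mathcal Z$ by Lemma \ref{compact}.

For $(s,Q)\in\mathcal Z$, let $\beta(s,Q)$ be the second largest eigenvalue of the compact operator $pW^{1/2}(A+1)^{-1}W^{1/2}$ on $L^2_e$. It is continuous on $\mathcal Z$. By the Birman-Schwinger principle and Proposition \ref{basic} (iv), $Q$ has Morse index one if and only if $\beta\le1$. Proposition \ref{second} says that $\beta\ne1$ on $\mathcal Z$. Hence the set $\mathcal Z_1$ of solutions of Morse index one is open and closed in $\mathcal Z$.

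The operator $v\mapsto G_s*(pWv)$ is compact on $Y$, as one sees by approximating $G_s$ in $L^1$ and $W$ in $L^\infty$ by test functions. Thus $\partial_uF$ is invertible on $\mathcal Z_1$ by Theorem \ref{general} (i). By the implicit function theorem, the projection $\mathcal Z_1\to[s_0,1]$ is a local homeomorphism. Since $\mathcal Z_1$ is compact, all its fibers have the same finite number of points.

For $s=1$, the equation $-\Delta Q+Q=Q^p$ has exactly one positive solution in $H^1(\R^2)$ up to translations \cite{GNN,Kwong}. It is the minimizer on the Nehari manifold, so it has Morse index one. Hence the fiber over $s_0$ is a single point.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By the scaling $Q_\omega(x,y)=\omega^{1/(p-1)}Q_1(\sqrt\omega x,\omega y)$, we may take $\omega=1$. A ground state $u$ minimizes the quotient
\begin{equation}\label{quot}
\langle(A+\omega)u,u\rangle/\|u\|_{L^{p+1}}^2 .
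\end{equation}
Replacing $u$ by $|u|$ does not increase the numerator, so $Q:=|u|$ is also a ground state. From $G*|u|^p=|u|=|G*(|u|^{p-1}u)|$ and $G>0$, we get $u=e^{i\theta}Q$ with a constant $\theta$. The second variation of \eqref{quot} gives $\langle L_+v,v\rangle\ge0$ whenever $(v,Q^p)=0$. Hence $Q$ has Morse index one, and Theorem \ref{general} with $s=1/2$ applies.
\end{proof}

\section{Stability result}\label{sec-stab}
In this section and the next one, $s=1/2$. Let $\Sigma(\mu)$ be the set of minimizers of $\mathcal H$ on $\{u\in X\mid\mathcal M(u)=\mu\}$.

\begin{lemma}\label{orbit}
Let $1<p<7/3$ and $\mu=\mathcal M(Q_\omega)$. Then $\Sigma(\mu)=\mathcal O_\omega$.
\end{lemma}
\begin{proof}
Let $\mathcal M(u)=\mu$. By scaling, there is $\lambda>0$ with $\|Q_\lambda\|_{L^{p+1}}=\|u\|_{L^{p+1}}$. Since $Q_\lambda$ minimizes \eqref{quot} with frequency $\lambda$, we have $\mathcal S_\lambda(u)\ge\mathcal S_\lambda(Q_\lambda)$. In other words,
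\[
\mathcal H(u)\ge\mathcal S_\lambda(Q_\lambda)-\lambda\mu=:d(\lambda).
\]
By Theorem \ref{main}, equality holds if and only if $u\in\mathcal O_\lambda$. The derivative
\[
d'(\lambda)=\mathcal M(Q_\lambda)-\mu=\lambda^{\frac2{p-1}-\frac32}\mathcal M(Q_1)-\mu
\]
is strictly increasing and vanishes at $\omega$. So $d$ attains its minimum only at $\omega$, where it equals $\mathcal H(Q_\omega)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{stab} for $p<7/3$]
Under Assumption \ref{ass}, the set $\Sigma(\mu)$ is stable by \cite[Theorem 1.2]{BIK}. The claim follows from Lemma \ref{orbit}.
\end{proof}

\section{Instability result}\label{sec-instab}
In view of \cite[Theorem 1.3]{BIK}, only the case $p=7/3$ remains. We show that the frequency drifts, using a modulation argument in the spirit of Weinstein~\cite{Wei}. By scaling, it suffices to treat $Q=Q_1$.

Since $p>2$, the map $(\omega,u)\mapsto u-G*(u_+^p-(\omega-1)u)$ is $C^2$ on $\R\times Y$. By non-degeneracy and the implicit function theorem, $\omega\mapsto Q_\omega$ is $C^2$ near $1$ with values in $Y$, and hence in $X$. Let $R_\omega=\partial_\omega Q_\omega$ and $R=R_1$, and let $L_\pm^\omega$ be the linearized operators at $Q_\omega$. Since $\mathcal M(Q_\omega)$ is constant for $p=7/3$, we have
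\begin{equation}\label{crit}
L_+^\omega R_\omega=-Q_\omega,\qquad(Q_\omega,R_\omega)=0,\qquad\partial_\omega\mathcal H(Q_\omega)=0 .
\end{equation}
By Proposition \ref{basic} (iv), there is a real even $\zeta\in X$ with $L_-\zeta=R$ and $(\zeta,Q)=0$. It satisfies $(R,\zeta)>0$.

\begin{lemma}\label{coer}
There are $c,C>0$ with the following property. If $\omega$ is close to $1$ and $v=v_1+iv_2\in X$ is even, with $(v_1,\zeta)=(v_2,Q)=0$, then
\[
\langle L_+^\omega v_1,v_1\rangle+\langle L_-^\omega v_2,v_2\rangle\ge c\|v\|_X^2-C(v_1,Q_\omega)^2 .
\]
\end{lemma}
\begin{proof}
By continuity, we may take $\omega=1$. Both forms are compact perturbations of $\|\cdot\|_X^2$. So it is enough to check that they are positive on non-zero even functions orthogonal to $\{Q,\zeta\}$ and to $Q$, respectively. For $L_-$ this is Proposition \ref{basic} (iv).

Let $v_1\ne0$ be orthogonal to $Q$ and $\zeta$, and suppose that $\langle L_+v_1,v_1\rangle\le0$. Then $v_1$ and $R$ are linearly independent, and by \eqref{crit} we have $L_+\le0$ on their span. This is impossible, since the second eigenvalue of $L_+$ on $L^2_e$ is positive.
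\end{proof}

\begin{proof}[Proof of Theorem \ref{stab} for $p=7/3$]
For small $\delta>0$, let $\psi$ be the solution with the initial datum
\[
\psi_0=\big(1-\delta^2\|R\|_{L^2}^2/\|Q\|_{L^2}^2\big)^{1/2}Q+i\delta R .
\]
It is even by uniqueness. It satisfies $\mathcal M(\psi)=\mathcal M(Q)$ and $\mathcal H(\psi)-\mathcal H(Q)=O(\delta^2)$. By the implicit function theorem, we can write
\[
\psi(t)=e^{i\theta(t)}(Q_{\omega(t)}+v(t)),\qquad v=v_1+iv_2,\qquad(v_1,\zeta)=(v_2,Q)=0,
\]
as long as $|\omega-1|\le\eta$ and $\|v\|_X\le\eta$, where $\eta>0$ is small. Here $\theta$ and $\omega$ are $C^1$, because $\psi$ is $C^1$ with values in $X^*$. Initially, $\omega=1$ and $v_2=\delta R$. The constants below do not depend on $\eta$ and $\delta$.

The conservation laws and \eqref{crit} give $2(v_1,Q_\omega)=-\|v\|_{L^2}^2$ and $\mathcal S_\omega(\psi)-\mathcal S_\omega(Q_\omega)=O(\delta^2)$. By Lemma \ref{coer}, $\|v\|_X\le C\delta$. Thus, for $\delta\ll\eta$, the solution and its decomposition persist until $|\omega-1|=\eta$.

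With $\sigma:=\dot\theta-\omega$, the equation \eqref{WS} becomes
\begin{align*}
\partial_tv_1+\dot\omega R_\omega&=L_-^\omega v_2+\sigma v_2+O(\delta^2),\\
-\partial_tv_2&=L_+^\omega v_1+\sigma(Q_\omega+v_1)+O(\delta^2)
\end{align*}
in $X^*$. Pairing the second equation with $Q$ gives $\sigma=O(\delta)$. Put $\mathcal P:=(v_2,R_\omega)$. We pair the first equation with $\zeta$ and use $\|L_-^\omega\zeta-R_\omega\|_{L^2}=O(\eta)$ to obtain
\begin{equation}\label{drift}
(R_\omega,\zeta)\,\dot\omega=\mathcal P+O(\eta\delta+\delta^2).
\end{equation}
In particular, $\dot\omega=O(\delta)$. Pairing the second equation with $R_\omega$ and using \eqref{crit}, we find
\[
\dot{\mathcal P}=(v_1,Q_\omega)-\sigma(v_1,R_\omega)+\dot\omega\,(v_2,\partial_\omega R_\omega)+O(\delta^2)=O(\delta^2).
\]
Since $\mathcal P(0)=\delta\|R\|_{L^2}^2$, we have $\mathcal P\ge\frac12\delta\|R\|_{L^2}^2$ for $t\le c_1/\delta$. We fix $\eta$ so small that \eqref{drift} gives $\dot\omega\ge c_2\delta$ for these $t$. Then $\omega(t)$ reaches the value $\omega_*:=1+\min\{\eta,c_1c_2\}$, which does not depend on $\delta$. At that time,
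\[
\|\partial_x\psi(t)\|_{L^2}=\sqrt{\omega_*}\,\|\partial_xQ\|_{L^2}+O(\delta).
\]
So $\psi(t)$ is at a distance from $\mathcal O_1$ which is bounded below, while $\psi_0\to Q$ as $\delta\to0$.
\end{proof}

\appendix
\section{Some properties of positive solutions}
This appendix contains the standard facts used above (compare \cite{EPB,FL,GHS}), with proofs for all parameters in \eqref{sub}. We put $\gamma:=\frac{1+s}{2s}$. The last condition in \eqref{sub} reads $\gamma<\frac{p+1}{p-1}$, so we can fix $r>1$ with
\[
\max\Big\{\gamma,\frac{p+1}p\Big\}<r'<\frac{p+1}{p-1},\qquad\frac1r+\frac1{r'}=1 .
\]

\begin{lemma}\label{kernel}
$G$ is positive, even, and strictly decreasing in $|x|$ and in $|y|$. It satisfies $\|G\|_{L^1}=1$, $G\in L^r$ and $\partial_xG\in L^1$. If $r$ is chosen for $s=s_0$, then $s\mapsto G_s$ is bounded in $L^r$ and continuous in $L^1$ on $[s_0,1]$.
\end{lemma}
\begin{proof}
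We have $G=\int_0^\infty e^{-t}h_t(x)P_t(y)\,dt$, where $h_t$ is the heat kernel and $P_t$ is a mixture of centered Gaussian densities. By scaling, $\|h_tP_t\|_{L^r}\le Ct^{-\gamma/r'}$ and $\|h_t'\|_{L^1}\le Ct^{-1/2}$. Finally, $P_t(y)$ is continuous in $s$ by Fourier inversion, and Scheff\'e's lemma gives the continuity in $L^1$.
\end{proof}

\begin{proposition}\label{basic}
Let $Q$ be a positive solution to \eqref{eq}.
\begin{enumerate}
\item[\rm(i)] $Q>0$, $Q\in H^1(\R^2)$, and $Q,\partial_xQ,\partial_{xx}Q\in L^1\cap C_0$.
\item[\rm(ii)] A translate of $Q$ is centered.
\end{enumerate}
If $Q$ is centered, then the following also hold.
\begin{enumerate}
\item[\rm(iii)] The function $R:=\frac1{p-1}Q+\frac12x\partial_xQ+\frac1{2s}y\partial_yQ$ lies in the domain of $L_+$, and
\begin{equation}\label{poh}
L_+R=-Q,\qquad\|Q\|_{L^2}^2=\Big(1-\gamma\,\frac{p-1}{p+1}\Big)\|Q\|_{L^{p+1}}^{p+1}.
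\end{equation}
\item[\rm(iv)] $L_-\ge0$, with kernel spanned by $Q$. On functions odd in $x$, we have $L_+\ge0$, with kernel spanned by $\partial_xQ$. The same holds for $y$.
\end{enumerate}
\end{proposition}
\begin{proof}
(i) We have $Q\in L^{p+1}$ and $Q=G*Q^p$. Suppose that $Q\in L^q$ with $q\ge p+1$. By Young's inequality, either $Q\in L^\infty$, or we can lower $1/q$ by at least $\frac1{r'}-\frac{p-1}{p+1}>0$. Hence $Q$ is bounded, uniformly continuous and positive, and $Q\in C_0$. Thus $Q^p\le\frac12Q+C\mathbf 1_B$ for a ball $B$. Iterating this in $Q=G*Q^p$ gives $Q\in L^1$.

Next, $\partial_xQ=\partial_xG*Q^p$ and $\partial_{xx}Q=\partial_xG*(pW\partial_xQ)$ belong to $L^1\cap C_0$. Finally, convolution with $G$ gains $2s$ derivatives, and $u\mapsto|u|^p$ preserves $H^\sigma\cap L^\infty$ for $0\le\sigma\le1$. Hence $Q\in H^1$.

(ii) We use moving planes in integral form \cite{CLO}. Let $z^\lambda$ be the reflection of $z$ in the line $x=\lambda$, and put $Q^\lambda(z)=Q(z^\lambda)$. On $\Omega_\lambda:=\{x>\lambda\}$,
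\begin{equation}\label{mp}
(Q-Q^\lambda)(z)=\int_{\Omega_\lambda}\big(G(z-z')-G(z^\lambda-z')\big)\big(Q^p-(Q^\lambda)^p\big)(z')\,dz',
\end{equation}
and the kernel is positive. Put $w=(Q-Q^\lambda)_+\mathbf 1_{\Omega_\lambda}$ and $E_\lambda=\{w>0,\ pW\ge\frac12\}$. Then
\[
\|w\|_{L^\infty}\le\big(\tfrac12+C|E_\lambda|^{1/r'}\big)\|w\|_{L^\infty}.
\]
So $w=0$ whenever $|E_\lambda|$ is small, and in particular for large $\lambda$.

Let $\lambda_*$ be the least number such that $w=0$ for all $\lambda\ge\lambda_*$. By \eqref{mp}, for these $\lambda$ either $Q\equiv Q^\lambda$ or $Q<Q^\lambda$ on $\Omega_\lambda$. The second case cannot occur for $\lambda=\lambda_*$, since it would give $|E_\lambda|\to0$ as $\lambda\to\lambda_*$. The first case then cannot occur for $\lambda>\lambda_*$, since $Q$ is not periodic. This proves the symmetry and the strict monotonicity in $x$. The argument for $y$ is the same.

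(iii) By monotonicity, $\int|x\partial_xQ|$ and $\int|y\partial_yQ|$ are at most $\int Q$. Hence $Q_\omega=\omega^{1/(p-1)}Q(\omega^{1/2}x,\omega^{1/(2s)}y)$ is differentiable in $L^1$ at $\omega=1$, with derivative $R$. Differentiating $Q_\omega=G*(Q_\omega^p-(\omega-1)Q_\omega)$, we get $R=G*(pWR-Q)$. Repeated use of Young's inequality gives $R\in L^2$, and so $L_+R=-Q$. Pairing this with $Q$ gives $\|Q\|_{L^2}^2=(p-1)(Q^p,R)$, which is the second identity.

(iv) The compact operator $W^{1/2}(A+1)^{-1}W^{1/2}$ has a positive kernel. So does its restriction to functions odd in $x$, viewed as an operator on $L^2(\Omega_0)$. These two operators have the non-negative eigenfunctions $W^{1/2}Q$ and $-W^{1/2}\partial_xQ$, with eigenvalues $1$ and $1/p$. By the Perron-Frobenius theorem, these are their largest eigenvalues and they are simple. The claim follows from the Birman-Schwinger principle.
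\end{proof}

\section{Tools for compactness}
\begin{lemma}\label{compact}
Let $(s_0,p)$ satisfy \eqref{sub}. The set of pairs $(s,Q)$, where $s\in[s_0,1]$ and $Q$ is a centered positive solution to \eqref{eq}, is compact in $[s_0,1]\times Y$.
\end{lemma}
\begin{proof}
All constants below depend only on $s_0$ and $p$. Put $N=\int Q^{p+1}$ and $M=\int Q=\int Q^p$. By \eqref{poh} and H\"older's inequality, $cN\le\|Q\|_{L^2}^2\le M^{1-1/p}N^{1/p}$. Hence $N\le CM$.

For $\kappa>0$, the function $Q\sin\kappa y$ is odd in $y$. By Proposition \ref{basic} (iv),
\[
(p-1)\int Q^{p+1}\sin^2\kappa y\le\langle L_-(Q\sin\kappa y),Q\sin\kappa y\rangle
\le\langle L_-(e^{i\kappa y}Q),e^{i\kappa y}Q\rangle\le\kappa^{2s}N .
\]
In the last step we used $L_-Q=0$, the bound $\|Q\|_{L^2}^2\le N$, and the inequality $|\eta+\kappa|^{2s}+|\eta-\kappa|^{2s}\le2|\eta|^{2s}+2\kappa^{2s}$. We average over $\kappa\in(0,1/\rho)$ and argue in the same way in $x$. For $B=[-\rho,\rho]^2$ with $\rho\ge1$, this gives $\int_{B^c}Q^{p+1}\le C\rho^{-2s_0}N$. Hence, for a fixed large $\rho$,
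\[
\int_{B^c}Q^p\le(C\rho^{-2s_0}N)^{1-1/p}M^{1/p}\le M/2 .
\]
Therefore $M\le2\int_BQ^p\le CN^{p/(p+1)}\le CM^{p/(p+1)}$, so $M$ and $N$ are bounded. Next,
\[
\|Q\|_{L^\infty}\le\|G\|_{L^r}\|Q^p\|_{L^{r'}}\le C\|Q\|_{L^\infty}^{p-(p+1)/r'},
\]
and the exponent is less than one. Also $\|Q\|_{L^\infty}\le\|Q\|_{L^\infty}^p$. Thus $1\le\|Q\|_{L^\infty}\le C$.

Since $\{G_s\}$ is compact in $L^1$, the functions $Q=G_s*Q^p$ are uniformly equicontinuous. They are decreasing in $|x|$ and $|y|$ and bounded in $L^1$, so they tend to zero at infinity uniformly. Hence every sequence $(s_n,Q_n)$ has a subsequence along which $s_n\to s$ and $Q_n\to Q\neq0$ uniformly. By the $L^1$ bound, $Q_n^p\to Q^p$ in $Y$. It follows that $Q_n=G_{s_n}*Q_n^p\to G_s*Q^p=Q$ in $Y$. The limit is an even positive solution, so it is centered.
\end{proof}

\end{document}
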